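\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[A one-sided estimate for elliptic integrands]
{A one-sided curvature estimate for all parametric elliptic integrands;
The lowest sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The one-sided curvature estimate says that an embedded minimal disk in
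$\RR^3$ which approaches a plane without crossing it is a graph. This
paper concerns the problem of extending the estimate from area to an
arbitrary parametric elliptic functional. We prove that, for every such
functional, the sheets nearest to the plane are graphs. There is no
restriction on the ellipticity and no assumption of stability or bounded
area. The genus is also arbitrary: simple connectivity is replaced by
zero flux.

Let $F:\RR^3\setminus\{0\}\to(0,\infty)$ be smooth and positively
homogeneous of degree one, with $D^2F(\nu)$ positive definite on
$\nu^\perp$ for each $\nu$. It need not be even. A surface $\Sigma$ with
unit normal $\nn$ is \emph{$F$-minimal} if it is a critical point of
$\int_\Sigma F(\nn)$. Equivalently, the $\RR^3$-valued one-form
\begin{equation}\label{e:flux}
DF(\nn)\times dx
\end{equation}
is closed on $\Sigma$. If its integral over every closed curve vanishes,
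then $\Sigma$ has \emph{zero flux}. In particular, disks have zero flux.

A \emph{properly embedded} surface in an open ball $B$ will be a smooth
surface $\Sigma$, possibly disconnected, which is a closed subset of $B$
and is oriented as a boundary. That is, there is a union $\Omega$ of
components of $B\setminus\Sigma$ so that $\nn$ always points from
$\Omega$ into its exterior. The condition on the orientation is no
restriction if $\Sigma$ is connected or $F$ is even. By a \emph{sheet} of
$B_r\cap\Sigma$ we mean a component which is contained in the graph of a
function $g$ on the horizontal disk $D_r$ with
\begin{equation}
0<g\le r/2\quad\text{and}\quad |\nabla g|+r\,|\nabla^2g|\le1\,.
\end{equation}

\begin{Thm}\label{t:main}
Given $F$, there exists $p>1$ with the following property. Let
$\Sigma\subset\{x_3>0\}$ be a properly embedded $F$-minimal surface in
$B_{2r}$ with zero flux. Let $k\ge1$ be an integer and set
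$\epsilon=(2k)^{-p}$. If a component of $B_r\cap\Sigma$ meets
$B_{\epsilon r}$, then either it is a sheet or it lies above $k$ distinct
sheets.
\end{Thm}

Thus the $k$ lowest components that come near the origin are graphs with
bounded curvature, however complicated $\Sigma$ is above them. One
consequence is an $\epsilon$-regularity theorem for any multiplicity and
any genus:

\begin{Cor}\label{c:mult}
Given $F$ and $N$, there exists $\epsilon>0$ so that the following holds
for $\Sigma$ as in Theorem \ref{t:main}. If $B_r\cap\Sigma$ has area at
most $Nr^2$, or has at most $N$ components, then each of its components
that meets $B_{\epsilon r}$ is a sheet.
\end{Cor}

Another is that a ball touching the surface at one point controls it on a
neighborhood of definite size:

\begin{Cor}\label{c:ball}
Given $F$, there exists $\delta>0$ with the following property. Let
$\Sigma\ni y$ be a properly embedded $F$-minimal surface in $B_r(y)$ with
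zero flux. If $y$ lies on the boundary of an open ball of radius $r$
disjoint from $\Sigma$, then the component of $B_{\delta r}(y)\cap\Sigma$
through $y$ is a graph with $|A|\le(\delta r)^{-1}$.
\end{Cor}

Two examples should be kept in mind. Small catenoids show that the flux
hypothesis is needed. A pair of planes crossing at a small angle shows
that embeddedness is needed. Seen from below, these planes form a wedge,
and most of our work goes into showing that an embedded surface with zero
flux cannot imitate this wedge.

For area and for disks, the estimate is theorem 0.2 of Colding and
Minicozzi's paper \cite{CM3}; see \cite{CM5} for a recent account. Meeks
and Tinaglia extended it to disks of constant mean curvature in
\cite{MeTi1}, and used zero flux as a substitute for simple connectivity,
in genus zero, in \cite{MeTi2}. The proof in \cite{CM3} depends on
curvature estimates for stable surfaces with no area bound. Such estimates
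were obtained for $F$ close to area in \cite{CM1}, and the recent stable
Bernstein theorem of De Rosa, Halavati, and Wang \cite{DHW} assumes that
the ellipticity ratio is less than $8$. For general $F$ there is also no
monotonicity formula, \cite{Al}. The closest earlier result that applies
to every $F$ is the estimate of Schoen and Simon \cite{ScSi}, which
requires both simple connectivity and an area bound. As far as we know,
Theorem \ref{t:main} is new even for area when the genus is unrestricted.

In one respect we obtain less than \cite{CM3}. There a single $\epsilon$
works for all components, whereas our $\epsilon$ depends, polynomially, on
the number $k$ of sheets. We do not know whether this dependence can be
removed for every $F$.

The results above will follow from a statement about the lowest sheet in a
cylinder. For $y\in\Sigma$, a unit vector $e$, and $s>0$, let
$\cC(y,e,s)$ be the closed solid cylinder with center $y$, axis in the
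direction $e$, radius $s$, and height $2s$. We only consider cylinders
contained in the ball $B$ where $\Sigma$ is properly embedded.

\begin{Def}
The cylinder $\cC=\cC(y,e,s)$ is \emph{$\epsilon$-flat} if
$\langle z-y,e\rangle\ge-\epsilon s$ for all $z\in\cC\cap\Sigma$. It is
\emph{good} if $\cC\cap\Sigma$ contains a graph, with gradient at most
$1$, over the disk of radius $s/4$ about $y$ in $y+e^\perp$, and no point
of $\cC\cap\Sigma$ lies directly beneath this graph.
\end{Def}

\begin{Thm}\label{t:cyl}
Given $F$, there exists $\epsilon_0>0$ so that, for any properly embedded
$F$-minimal surface with zero flux, every $\epsilon_0$-flat cylinder is
good.
\end{Thm}

To prove this, we take a counterexample on the smallest scale and
linearize its lower envelope. The result is a superharmonic function.
Zero flux prevents its singular set from having compact components, and
this leads to limits that are wedges. We choose the wedge of least angle
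and follow it to smaller scales. It cannot persist forever, since the
surface is smooth and embedded. At most points of the edge, it can only be
lost by slowly tilting over an unbounded number of scales. A square
function estimate rules this out.

Several of these ideas have antecedents. Linearizing a nearly flat surface
in the viscosity sense goes back to \cite{CaCo} and \cite{Sa}, and the use
of a smallest bad scale is modeled on \cite{CM4}. Part (b) of Lemma
\ref{l:env} replaces the argument with a closed graphical curve and
Rad\'o's theorem in \cite{CM2}. The estimate in Section \ref{s:sq} is a
nonlinear form of Calder\'on's theorem \cite{Ca}, proved with the change
of variables and integration by parts familiar from \cite{KePi}. The
stopping time construction in Section \ref{s:follow} is of the type
introduced in \cite{DaSe}.

Throughout, $\Pi$ is the projection to $\{x_3=0\}=\RR^2$, $B_s(y)$ is an
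open ball in $\RR^3$, $D_s(x)$ is an open disk in $\RR^2$, and $A$ is the
second fundamental form. An $F$-minimal graph with upward normal satisfies
\begin{equation}\label{e:graph}
\dv a(\nabla u)=0\,,\qquad a(q)=D_q\,[F(-q,1)]\,.
\end{equation}
For the downward normal, replace $F(\nu)$ by $F(-\nu)$. If $u$ is
Lipschitz and $\ell$ is affine, then $a(\nabla u)-a(\nabla\ell)$ is a
uniformly elliptic matrix times $\nabla(u-\ell)$. Hence, when $u$ is a
supersolution, the local maximum principle and the weak Harnack inequality
(theorems 8.17 and 8.18 of \cite{GiTr}) apply to $u-\ell$. When $u$ is a
solution, it is smooth and the usual interior estimates apply to $u-\ell$.

\section{The lower envelope}\label{s:env}

In this section, we replace the surface by a Lipschitz supersolution and
establish four properties of it. These are all that will be used about
$\Sigma$ in Sections \ref{s:lim}--\ref{s:follow}.

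Let $\Sigma$ be as in Theorem \ref{t:cyl}, and suppose that
$\cC=\cC(0,e_3,1)$ is $\epsilon$-flat with $\epsilon$ small. The points of
$\cC$ that can be joined to its bottom by a vertical segment missing
$\Sigma$ form a connected set. After possibly reversing $\nn$ and
replacing $F(\nu)$ by $F(-\nu)$, this set lies in $\Omega$. Put
$\lambda=\epsilon^{1/2}$ and
\begin{equation}
u(x)=\min_{y\in\cC\cap\Sigma}\,\big(y_3+\lambda\,|x-\Pi y|\big)\,.
\end{equation}
Then $u$ is $\lambda$-Lipschitz, $-\epsilon\le u(x)\le\lambda|x|$, and
$u(\Pi z)\le z_3$ for $z\in\cC\cap\Sigma$.

A point $y$ where the minimum is attained will be called a \emph{foot} of
$x$. The function $u$ decreases at rate $\lambda$ along the segment from
$x$ to $\Pi y$, and $u(\Pi y)=y_3$. If $x\in D_{1/3}$, then
$|x-\Pi y|\le|x|+\lambda$, so $y$ is in the interior of $\cC$. Moreover,
$\cC\cap\Sigma$ lies above the cone $z_3=y_3-\lambda|\Pi z-\Pi y|$. Hence,
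near $y$, $\Sigma$ is a graph with upward normal and with slope at most
$\lambda$ at $y$.

Let $K$ be the set of points in $D_{1/3}$ having no neighborhood over
which the graph of $u$ lies in $\Sigma$. It is relatively closed, and $u$
is a smooth solution of \eqref{e:graph} on $D_{1/3}\setminus K$.

\begin{Lem}\label{l:env}
The following hold in $D_{1/3}$:
\begin{enumerate}
\item[(a)] $\mu=-\dv a(\nabla u)$ is a nonnegative measure supported in
$K$.
\item[(b)] If $W\Subset D_{1/3}$ is open and $\partial W\cap K=\emptyset$,
then $W\cap K=\emptyset$.
\item[(c)] If $x\in K$, then
$\liminf_{x'\to x}\,(u(x')-u(x))/|x'-x|=-\lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
If a smooth function $\phi$ touches $u$ from below at $x$, then a
translate of its graph touches $\Sigma$ from below at a foot of $x$.
Therefore $\dv a(\nabla\phi)(x)\le0$, so $u$ is a viscosity supersolution.
The same is true, on slightly smaller disks, for the semiconcave
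$\lambda$-Lipschitz functions
\[
u_\eta(x)=\min_{x'}\,\big(u(x')+|x-x'|^2/(2\eta)\big)\,.
\]
By Alexandrov's theorem, $Da(\nabla u_\eta):\nabla^2u_\eta\le0$ almost
everywhere. For mollifications of $u_\eta$, the corresponding expression
is bounded above and converges almost everywhere. Fatou's lemma gives
$\dv a(\nabla u_\eta)\le0$ as a distribution. Since
$\nabla u_\eta\to\nabla u$ almost everywhere along a sequence $\eta\to0$,
we get (a).

For (b), choose a smoothly bounded open set $W'$ with
$K\cap W\subset W'\Subset W$. The graph of $u$ over $\partial W'$ is a
union of closed curves in $\Sigma$. Up to sign, the integral of the third
component of \eqref{e:flux} over these curves is $\mu(W')$. Hence
$\mu(W')=0$, and $u$ is a smooth solution on $W'$.

The open set $W'\setminus K$ meets every component of $W'$. It is also
closed in $W'$. Namely, over a limit point $x$, the graph of $u$ meets
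$\Sigma$ and has the same oriented tangent plane. So $\Sigma$ is locally
the graph of a solution $g$, and $g=u$ on an open set accumulating at $x$.
Unique continuation gives $g=u$ near $x$. This proves (b).

Finally, (c) is clear if $x$ has a foot with $\Pi y\ne x$. Otherwise, its
only foot is $y=(x,u(x))$, and near $y$ the surface is the graph of a
function $g\ge u$. If $|\nabla g(x)|=\lambda$, then (c) again follows.
Suppose that $|\nabla g(x)|<\lambda$. The feet of points near $x$ are near
$y$, so they lie on the graph of $g$. The gradient bound then forces $u=g$
near $x$, contrary to $x\in K$.
\end{proof}

The fourth property holds when Theorem \ref{t:cyl} is already known on
smaller scales.

\begin{Lem}\label{l:ind}
There exists $c=c(F)>0$ so that the following holds for $\epsilon$ small.
Suppose that every $\epsilon$-flat cylinder contained in $\cC$ with radius
at most $1/2$ is good. If $D_s(x)\subset D_{1/3}$, $\ell$ is affine,
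$|\nabla\ell|\le\lambda/2$, and
\[
\fint_{D_s(x)}|u-\ell|\le c\,\epsilon\,s\,,
\]
then $D_{s/100}(x)\cap K=\emptyset$.
\end{Lem}

\begin{proof}
For $c$ small, the local maximum principle gives
\begin{equation}\label{e:below}
u\ge\ell-\epsilon s/8\quad\text{on }D_{s/2}(x)\,,
\end{equation}
and there is $x_0\in D_{s/200}(x)$ with $u(x_0)\le\ell(x_0)+\epsilon s/8$.
Along the segment from a point to the projection of one of its feet,
$u-\ell$ decreases at rate at least $\lambda/2$. Combining this with
\eqref{e:below} shows that, for fixed $C$ and small $\epsilon$,
\begin{equation}\label{e:foot}
x'\in D_{s/4}(x),\quad (u-\ell)(x')\le C\epsilon s
\quad\Longrightarrow\quad |\Pi y'-x'|\le(2C+1)\,\lambda\,s
\end{equation}
for every foot $y'$ of $x'$.

Let $y$ be a foot of $x_0$. Then $|\Pi y-x|\le s/100$ and
$y_3\le\ell(\Pi y)+\epsilon s/8$. Let $e$ be the upward normal to the
graph of $\ell$. The cylinder $\cC'=\cC(y,e,s/4)$ is contained in $\cC$
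and projects into $D_{s/2}(x)$. It is $\epsilon$-flat by \eqref{e:below},
and so it is good.

Let $G$ be the resulting graph. Its height over $y+e^\perp$ is at least
$-\epsilon s/4$ everywhere and is at most $0$ at the center. By the
Harnack inequality and interior estimates, over the disk of radius $s/20$
its height is at most $C\epsilon s$ and its gradient is at most
$C\epsilon$. Consequently, $G$ contains the vertical graph of a function
$g$ on $D_{s/50}(x)$ with
\[
|g-\ell|+s\,|\nabla g-\nabla\ell|\le C\,\epsilon\,s\,.
\]
In particular, $|\nabla g|<\lambda$.

Let $y'$ be a foot of a point $x'\in D_{s/100}(x)$. Since $u\le g$,
\eqref{e:foot} gives $\Pi y'\in D_{s/50}(x)$. Moreover,
$\ell(\Pi y')-\epsilon s/8\le y'_3\le g(\Pi y')$. Thus $y'$ is in $\cC'$
and lies on or beneath $G$. As $\cC'$ is good, $y'\in G$. Now
$|\nabla g|<\lambda$ implies that $\Pi y'=x'$. Hence $u=g$ on
$D_{s/100}(x)$.
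\end{proof}

\section{Linear limits and the wedge of least angle}\label{s:lim}

Dividing the envelope by $\epsilon$ and letting $\epsilon\to0$ leads to
the following setting.

\begin{Def}
Let $U\subset\RR^2$ be open. Let $w_j$ be Lipschitz functions on open sets
$U_j$ which eventually contain each compact subset of $U$, and let $K_j$
be closed in $U_j$. Let $a_j:\RR^2\to\RR^2$ be smooth, with $a_j(0)=0$,
and suppose that $Da_j-I$ and each of its derivatives tend to zero
uniformly. The sequence is \emph{admissible} on $U$ if there are
$c\in(0,1)$ and $\Lambda_j\to\infty$ so that:
\begin{enumerate}
\item[(A1)] $\mu_j=-\dv a_j(\nabla w_j)$ is a nonnegative measure
supported in $K_j$.
\item[(A2)] If $W\Subset U_j$ is open and $\partial W\cap K_j=\emptyset$,
then $W\cap K_j=\emptyset$.
\item[(A3)] If $x\in K_j$, then
$\liminf_{x'\to x}(w_j(x')-w_j(x))/|x'-x|\le-\Lambda_j$.
\item[(A4)] If $D_s(x)\subset U_j$, $\ell$ is affine,
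$|\nabla\ell|\le\Lambda_j$, and $\fint_{D_s(x)}|w_j-\ell|\le cs$, then
$D_{cs}(x)\cap K_j=\emptyset$.
\end{enumerate}
\end{Def}

The next proposition is the main step toward Theorem \ref{t:cyl}. Its
proof will be completed in Section \ref{s:follow}.

\begin{Pro}\label{p:key}
If a sequence is admissible on $U$ and is bounded in
$L^1_{\rm loc}(U)$, then each compact subset of $U$ is disjoint from $K_j$
for $j$ large.
\end{Pro}

By a \emph{rescaling} of an admissible sequence we mean a sequence
\begin{equation}
v_j(y)=s_j^{-1}\,(w_j-\ell_j)(x_j+s_j\,y)\,,
\end{equation}
indexed by a subsequence, where $\ell_j$ is affine and
$|\nabla\ell_j|/\Lambda_j\to0$. It is admissible on any open set $V$ whose
compact subsets are eventually in its domains. Here $c$ is unchanged,
$\Lambda_j$ is replaced by $\Lambda_j/2$, and $a_j$ by
$a_j(\nabla\ell_j+\cdot\,)-a_j(\nabla\ell_j)$. Write $K_j'$ and $\mu_j'$
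for the rescaled sets and measures.

A \emph{limit} is the $L^1_{\rm loc}(V)$ limit of a rescaling. Limits can
be translated, rescaled, and changed by affine functions. By a diagonal
argument, an $L^1_{\rm loc}$ limit of limits is again a limit. For a limit
$v$, we write $\mu=-\Delta v$ and $S=\operatorname{spt}\mu$.

\begin{Lem}\label{l:cpt}
A rescaling that is bounded in $L^1_{\rm loc}(V)$ has a convergent
subsequence. If $v_j\to v$, then $\mu_j'\to\mu$ weakly, so $v$ is
superharmonic. Each compact subset of $V\setminus S$ eventually misses
$K_j'$, and the convergence is smooth there. No component of $S$ is
compact.
\end{Lem}

\begin{proof}
Locally, the $v_j$ are bounded below by the local maximum principle and
are bounded in $L^2$ by the weak Harnack inequality. Testing (A1) with
$\zeta^2/(v_j+C)$, for a cutoff $\zeta$, bounds $\nabla\log(v_j+C)$
locally in $L^2$. Hence $\nabla v_j$ is locally bounded in $L^1$. This
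gives compactness. Since $Da_j\to I$, it also gives $\mu_j'\to-\Delta v$.

If $v$ is harmonic near $x$, then $\fint_{D_s(x)}|v-\ell|\le cs/2$ for
some $s$ and $\ell$. By (A4), $D_{cs}(x)$ misses $K_j'$ for $j$ large.
Interior estimates give smooth convergence there.

If $S$ had a compact component, then there would be an open set
$W\Subset V$ meeting $S$ with $\partial W\cap S=\emptyset$. For $j$ large,
$\partial W$ misses $K_j'$. Then (A2) gives $\mu_j'(W)=0$, and so
$\mu(W)=0$, a contradiction.
\end{proof}

We will need a standard fact about logarithmic potentials. Set
$\mu_{x,s}(E)=s^{-1}\mu(x+sE)$.

\begin{Lem}\label{l:pot}
Suppose that $v$ is superharmonic near $x$ and $\mu(D_s(x))\le\eta s$ for
all small $s$. There are affine functions $\ell_s$ so that
$v_s(y)=s^{-1}(v-\ell_s)(x+sy)$ satisfies
\[
\limsup_{s\to0}\fint_{D_1}|v_s|\le C\,\eta\,,
\]
where $C$ is absolute. If also
$\mu_{x,s}\to2\theta\,\cH^1|_{n^\perp}$ for a unit vector $n$, then $v_s$
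converges in $L^1_{\rm loc}(\RR^2)$ to $-\theta\,|\langle y,n\rangle|$
plus an affine function.
\end{Lem}

\begin{proof}
A harmonic summand contributes $o(1)$ once its first order Taylor
polynomial is subtracted. So we can assume that $v$ is the potential of a
compactly supported measure and that the bound holds for all $s$.
Identify $\RR^2$ with $\CC$, and set $k(y,z)=\log|y-z|$ for $|z|\le1$ and
$k(y,z)=\log|1-y/z|+\operatorname{Re}(y/z)$ for $|z|>1$. For a suitable
$\ell_s$,
\[
v_s(y)=-\frac1{2\pi}\int k(y,z)\,d\mu_{x,s}(z)\,.
\]
Since $\int_{D_R}|k(y,z)|\,dy\le C_R(1+|z|)^{-2}$, the first claim
follows. The map $z\mapsto k(\cdot,z)\in L^1(D_R)$ is continuous off the
unit circle, so the same bound allows us to pass to the limit in the
second claim. The limit is $O(|y|\log|y|)$ at infinity and has the same
Laplacian as $-\theta|\langle y,n\rangle|$. The difference is therefore
affine.
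\end{proof}

\begin{Lem}\label{l:wedge}
If Proposition \ref{p:key} fails, then there is an admissible sequence on
$\RR^2$ which converges to $-|x_2|$ and has the following property. For
each of its limits, $S$ is countably rectifiable and
\begin{equation}\label{e:lower}
\mu\ge2\,\cH^1|_S\,.
\end{equation}
\end{Lem}

\begin{proof}
Start with a sequence for which the proposition fails. By Lemma
\ref{l:cpt}, it has a limit with $S\ne\emptyset$.

Consider any limit $v$. If $x\in S$, then (A4) shows that
$\fint_{D_s(x)}|v-\ell|\ge cs$ for all small $s$ and all affine $\ell$.
By Lemma \ref{l:pot}, $\limsup_{s\to0}\mu(D_s(x))/s\ge c/C$. The density
theorem (theorem 6.9 of \cite{Ma}) now gives $\cH^1|_S\le C'\mu$. In
particular, $S$ has locally finite length.

Let $D'\Subset D\Subset V$ be disks. By Lemma \ref{l:cpt}, each component
of $S\cap\overline D$ reaches $\partial D$. Hence only finitely many of
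them meet $D'$. A continuum of finite length is rectifiable (section 3.2
of \cite{Fa}). It follows that $S$ is countably rectifiable, and that it
has positive length if it is nonempty.

Let $2\theta(x)$ be the density of $\mu$ with respect to $\cH^1|_S$. At
$\cH^1$-almost every $x\in S$, we have $0<\theta(x)<\infty$ and
$\mu_{x,s}\to2\theta(x)\,\cH^1|_{T_xS}$. By Lemma \ref{l:pot}, $\theta(x)$
then belongs to
\[
\Theta=\{\theta>0\,:\,-\theta\,|\langle y,n\rangle|
\text{ is a limit on $\RR^2$ for some unit vector }n\}\,.
\]
Thus $\Theta\ne\emptyset$. By (A4), $\theta_*=\inf\Theta$ is at least $c$,
and a diagonal argument gives $\theta_*\in\Theta$. We have shown that
$\mu\ge2\theta_*\cH^1|_S$ for every limit. Take a rescaling that converges
to the wedge with slope $\theta_*$, rotate it, and divide it by
$\theta_*$. These operations preserve admissibility, after changing $a_j$,
$c$, and $\Lambda_j$ accordingly.
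\end{proof}

\section{A square function estimate along a Lipschitz graph}\label{s:sq}

We next consider a solution on the two sides of an almost horizontal
Lipschitz graph. We will see that if the gradient is at most of order $M$
and its jump across the graph is of order $1$, then its size on average is
at most of order $M^{1/2}$. In this section, $C$ denotes absolute
constants.

Fix a smooth even function $\varphi\ge0$ supported in $[-1,1]$ with
integral one. Let $\gamma:\RR\to\RR$ be $(4/M)$-Lipschitz, with
$\gamma'=0$ outside $[-10,10]$. For $s>0$, set
\begin{equation}\label{e:X}
\Gamma(t,s)=\int\gamma(t+s\tau)\,\varphi(\tau)\,d\tau\,,\qquad
X^\pm(t,s)=(t,\Gamma(t,s)\pm s)\,.
\end{equation}
Then
\begin{equation}\label{e:Gam}
\frac{|\Gamma-\gamma|}{s}+|\nabla\Gamma|+s\,|\nabla^2\Gamma|\le\frac CM\,,
\qquad\int_0^\infty\!\!\int_\RR s\,|\nabla^2\Gamma|^2\,dt\,ds
\le\frac C{M^2}\,.
\end{equation}
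The second bound is Plancherel's theorem: the Fourier transform in $t$ of
each second derivative of $\Gamma$ has modulus
$|\xi\,\hat\varphi^{(m)}(s\xi)\,\widehat{\gamma'}(\xi)|$ for some
$m\in\{0,1,2\}$.

\begin{Lem}\label{l:sq}
There is an absolute constant $C_0$ so that the following holds for
$M\ge C_0$. Let $a:\RR^2\to\RR^2$ be smooth with $a(0)=0$ and
$|Da-I|\le1/M$. Let $d:[-3,3]\to(0,1/2]$ be $1$-Lipschitz and set
$\cR=\{|t|\le3,\ d(t)\le s\le1\}$. Suppose that $w$ is a smooth solution
of $\dv a(\nabla w)=0$ near $X^+(\cR)\cup X^-(\cR)$ and that, on $\cR$,
\begin{equation}\label{e:hyp}
\begin{gathered}
|\nabla w(X^\pm)|\le2M\,,\qquad s\,|\nabla^2w(X^\pm)|\le1\,,\\
|\nabla w(X^+)-\nabla w(X^-)|\le4\,,\qquad|\nabla w(X^\pm(t,1))|\le2\,.
\end{gathered}
\end{equation}
Then
\[
\int_{-2}^2|\nabla w(X^+(t,d(t)))|^2\,dt\le C_0\,M\,.
\]
\end{Lem}

\begin{proof}
Write $a=(a^1,a^2)$ and define complex-valued functions $P$ and $N$ by
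\[
P=\partial_1w-i\,a^2(\nabla w)\,,\qquad
iP+N=\partial_2w+i\,a^1(\nabla w)\,.
\]
The one-form $P\,dx_1+(iP+N)\,dx_2$ is closed. Moreover, $N$ is a
$(C/M)$-Lipschitz function of $P$ that vanishes at $P=0$. The pullback of
this form by $X^\pm$ is $q^\pm dt+(\pm iq^\pm+E^\pm)\,ds$, where
\[
q^\pm=(1+i\Gamma_t)\,P+\Gamma_t\,N\,,\qquad
E^\pm=(i\Gamma_s\pm\Gamma_t)\,P+(\Gamma_s\pm1\mp i\Gamma_t)\,N\,,
\]
with $P$ and $N$ evaluated at $X^\pm$. Since it is closed,
\begin{equation}\label{e:CR}
q^\pm_s=\pm\,i\,q^\pm_t+E^\pm_t\,.
\end{equation}

From now on, $\nabla$ and $\Delta$ applied to these functions refer to
$(t,s)$. Set $Y=q^+-q^-$. By \eqref{e:Gam} and \eqref{e:hyp}, for $M$
large,
\begin{equation}\label{e:bds}
|q^\pm|\le CM\,,\qquad
|Y|+s\,|\nabla q^\pm|+s\,|\nabla E^\pm|+|q^\pm(t,1)|\le C\,.
\end{equation}
Differentiating the formula for $q^\pm$ gives
$|\nabla P|\le2|\nabla q^\pm|+CM|\nabla^2\Gamma|$. Hence
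\[
|\nabla E^\pm|\le\frac CM\,|\nabla q^\pm|+CM\,|\nabla^2\Gamma|\,.
\]
On the other hand, $Y_t=q^+_t-q^-_t$ and
$Y_s=i(q^+_t+q^-_t)+E^+_t-E^-_t$. Together with \eqref{e:CR}, this bounds
$|\nabla q^\pm|$ by $C(|\nabla Y|+|\nabla E^+|+|\nabla E^-|)$. Absorbing
for $M$ large, we get
\begin{equation}\label{e:qY}
|\nabla q^\pm|\le C\,|\nabla Y|+CM\,|\nabla^2\Gamma|\,,\qquad
|\nabla E^\pm|\le\frac CM\,|\nabla Y|+CM\,|\nabla^2\Gamma|\,.
\end{equation}

Applying $\partial_s\pm i\partial_t$ to \eqref{e:CR} gives
$\Delta q^\pm=\partial_tG^\pm$, where $G^\pm=E^\pm_s\pm iE^\pm_t$. Let
$(f,G)$ be either $(Y,G^+-G^-)$ or $(q^+,G^+)$. Fix a cutoff $\zeta(t)$
supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. The vector field
\[
\zeta^2\Big(s\,\langle f,\nabla f\rangle-\tfrac12\,|f|^2\,\partial_s
-s\,\langle f,G\rangle\,\partial_t\Big)
\]
has divergence
$\zeta^2s\,(|\nabla f|^2-\langle f_t,G\rangle)
+2\zeta\zeta's\,\langle f,f_t-G\rangle$. Integrating over $\cR$, and
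using \eqref{e:bds} and $|d'|\le1$, gives
\begin{equation}\label{e:green}
\left|\,\int_\cR\zeta^2s\,\big(|\nabla f|^2-\langle f_t,G\rangle\big)
-\frac12\int\zeta^2\,|f(t,d(t))|^2\,dt\,\right|
\le C\,\big(1+\sup_\cR|f|\big)\,.
\end{equation}

First take $f=Y$, which is bounded. By \eqref{e:qY} and \eqref{e:green},
\[
\int_\cR\zeta^2s\,|\nabla Y|^2\le
C+\int_\cR\zeta^2s\,|\nabla Y|
\Big(\frac CM\,|\nabla Y|+CM\,|\nabla^2\Gamma|\Big)\,.
\]
Absorbing and using \eqref{e:Gam}, the left side is at most $C$. By
\eqref{e:qY}, so is $\int_\cR\zeta^2s\,(|\nabla q^+|^2+|G^+|^2)$. Now take
$f=q^+$ in \eqref{e:green} to get $\int\zeta^2|q^+(t,d(t))|^2dt\le CM$.
Since $|\nabla w(X^+)|\le2|q^+|$, this proves the lemma.
\end{proof}

\section{Following the wedge to smaller scales}\label{s:follow}

The wedge in Lemma \ref{l:wedge} has mass $2$ per unit length. By
\eqref{e:lower}, all of this mass is needed just to carry the singular set
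along the edge. None is left over for bending or branching, so at most
points the same wedge is seen on every smaller scale until it has tilted
by a large amount. This will contradict Lemma \ref{l:sq}.

\begin{proof}
(of Proposition \ref{p:key}).
Suppose that the proposition fails, and let $w_j\to-|x_2|$ be given by
Lemma \ref{l:wedge}. We will choose a large absolute constant $M$, then a
small $\delta=\delta(M,c)\le1$, and then let $j\to\infty$. The constants
$C$ below are absolute. The index $j$ is often omitted.

\smallskip
\emph{Step 1: The singular set crosses a rectangle.}
By Lemma \ref{l:cpt}, on compact sets $K_j$ lies within $o(1)$ of the line
$\{x_2=0\}$. Suppose that each of the rectangles $[-60,-20]\times[-1,1]$
and $[20,60]\times[-1,1]$ contains a path from bottom to top missing
$K_j$. These paths and the segments $[-60,60]\times\{\pm1\}$ enclose
$D_1$. By (A2), $\mu_j(D_1)=0$, which is false for $j$ large. Hence, after
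a horizontal translation,
\begin{equation}\label{e:cross}
\text{every path from bottom to top in }Q=[-20,20]\times[-1,1]
\text{ meets }K_j\,.
\end{equation}
For each $|t|\le20$, choose a point $z(t)=(t,b(t))$ in $K_j\cap Q$.

\smallskip
\emph{Step 2: The stopping scale.}
Call $(t,s)$ a \emph{wedge pair} if there is an affine function $\ell$
with
\begin{equation}\label{e:pair}
|\nabla\ell|\le M\quad\text{and}\quad
\fint_{D_s(z(t))}\big|\,w-\ell+|x_2-b(t)|\,\big|\le\delta\,s\,.
\end{equation}
Let $h(t)$ be the infimum of the $r>0$ for which $(t,s)$ is a wedge pair
for all $s\in[r,200]$. Condition \eqref{e:pair} is closed in $s>0$. Since
$w_j\to-|x_2|$, we have $\sup h\to0$.

Let $(t,s)$ be a wedge pair, and let $x\in D_{s/2}(z(t))$ satisfy
$\pm(x_2-b(t))\ge s/M$. On $D_{s/M}(x)$, the average distance from $w$ to
the affine function $\ell\mp(x_2-b(t))$ is at most $\delta M^2s$. For
$\delta$ small, (A4) and interior estimates give
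\begin{equation}\label{e:face}
x\notin K_j\,,\qquad
|\nabla w(x)-\nabla\ell\pm e_2|+s\,|\nabla^2w(x)|\le1\,.
\end{equation}
Using this with $s=\max\{h(t),3|x-z(t)|\}$ and $M\ge12$, we get
\begin{equation}\label{e:cone}
|x_2-b(t)|\le\frac4M\,\big(|x_1-t|+h(t)\big)
\quad\text{for all }x\in K_j\cap Q\,.
\end{equation}

Taking infima over $|t'|\le20$, define
\[
d(t)=\inf\,\big(h(t')+|t-t'|\big)\,,\qquad
\gamma(t)=\inf\,\Big(b(t')+\frac4M\big(h(t')+|t-t'|\big)\Big)\,.
\]
Then $d\le h$, $d$ is $1$-Lipschitz, and $\gamma$ is $(4/M)$-Lipschitz.
By \eqref{e:cone}, $b\le\gamma\le b+8d/M$.

If $s>0$ and $s\ge d(t)$, then there is $t'$ with
\begin{equation}\label{e:near}
h(t')+|t-t'|\le2s\quad\text{and}\quad|b(t)-b(t')|\le8s/M\,.
\end{equation}
When $s\le50$, $(t',4s)$ is a wedge pair and
$D_s(z(t))\subset D_{4s}(z(t'))$. So there is an affine function
$\ell_{t,s}$ with
\begin{equation}\label{e:zyg}
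|\nabla\ell_{t,s}|\le M\quad\text{and}\quad
\fint_{D_s(z(t))}|w-\ell_{t,s}|\le Cs\,.
\end{equation}

We claim that $d>0$. If $d(t)=0$, then \eqref{e:zyg} holds for all small
$s$. Summing over dyadic scales gives $|\ell_{t,s}(z(t))-w(z(t))|\le Cs$.
The local maximum principle gives $w\ge\ell_{t,s}-Cs$ on $D_{s/2}(z(t))$.
Therefore $w(x)\ge w(z(t))-(M+C)|x-z(t)|$ near $z(t)$. This contradicts
(A3) for $j$ large.

Extend $\gamma|_{[-10,10]}$ by constants and define $X^\pm$ by
\eqref{e:X}. Given $|t|\le3$ and $d(t)\le s\le1$, choose $t'$ as in
\eqref{e:near}. Then $|\Gamma(t,s)-b(t')|\le Cs/M$. Hence \eqref{e:face},
for the wedge pair $(t',20s)$, applies at both points $X^\pm(t,s)$. This
gives the first three bounds in \eqref{e:hyp}. The fourth holds because
$w_j\to-|x_2|$ smoothly off the edge. Thus $w$ is a solution near
$X^\pm(\cR)$ and \eqref{e:hyp} holds on
\[
\cR=\{|t|\le3,\ d(t)\le s\le1\}\,.
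\]

\smallskip
\emph{Step 3: Limits along the edge.}
Let $\pi(x)=x_1$ and $m_j=\pi_\#(\mu_j|_Q)$, so that $m_j\to2\,dt$ on
$(-20,20)$. Take any $|t_j|\le10$ and $s_j\to0$ with $s_j\ge d(t_j)$.
Rescale about $z(t_j)$ on the scale $s_j$, subtracting $\ell_{t_j,s_j}$.
Summing \eqref{e:zyg} over dyadic scales gives
\begin{equation}\label{e:growth}
\fint_{D_R}|v_j|\le C\,R\,\log(2R)\quad\text{for }1\le R\le50/s_j\,.
\end{equation}
So a subsequence converges to a limit $v$ on $\RR^2$.

By \eqref{e:cone} and \eqref{e:near}, the rescaled sets $K_j\cap Q$ lie in
$\{|y_2|\le C(1+|y_1|)\}$. Hence the rescalings of $m_j$ converge weakly
to $\pi_\#\mu$. These rescaled sets contain $0$ and eventually meet any
given vertical line. By Lemma \ref{l:cpt}, $0\in S$ and $\pi(S)=\RR$. Now
\eqref{e:lower} gives
\begin{equation}\label{e:proj}
\pi_\#\mu\ge2\,dt\,.
\end{equation}

We claim that
\begin{equation}\label{e:rigid}
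\text{if $\pi_\#\mu=2\,dt$, then $v+|y_2|$ is affine.}
\end{equation}
In this case, $\cH^1(S\cap\pi^{-1}(I))\le|I|$ for every interval $I$. By
the area formula, the tangent to $S$ is horizontal almost everywhere, and
almost every vertical line meets $S$ exactly once. The projection of $S$
to the vertical axis therefore has measure zero. So each component of $S$
lies in a horizontal line and, being noncompact, is a ray or a line.
Consequently, $S$ is either one line or two disjoint closed rays with
opposite directions.

In the second case, for $R$ large there is a path from $(0,-R)$ to $(0,R)$
missing $S$. It misses the rescaled $K_j$ for $j$ large. So do its
vertical continuations to the bottom and top of the rescaled $Q$. This
contradicts \eqref{e:cross}. Hence $S=\{y_2=0\}$ and $\mu=2\cH^1|_S$.
Thus $v+|y_2|$ is harmonic, and it is affine by \eqref{e:growth}.

\smallskip
\emph{Step 4: Equality holds at most points.}
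Put $\tau_0=-5$ and $\tau_{i+1}=\tau_i+d(\tau_i)/2$, stopping once $5$ is
passed. This takes finitely many steps since $d$ is positive and
continuous. Let $J_i=[\tau_i,\tau_{i+1})$. Applying \eqref{e:proj} to an
arbitrary sequence of pairs $(\tau_i,d(\tau_i))$ shows that there are
$\eta_j\to0$ with
\[
\sigma_i:=m_j(J_i)-(2-\eta_j)\,|J_i|\ge0\quad\text{for all }i\,.
\]
Since $m_j\to2\,dt$, the measure $\sigma=\sum_i\sigma_i\,\delta_{\tau_i}$
has total mass $o(1)$. The weak type maximal inequality gives
$\eta_j'\to0$ and sets $E_j\subset[-1,1]$ with $|E_j|\ge1$ so that
\begin{equation}\label{e:max}
\sigma([t-r,t+r])\le\eta_j'\,r\quad\text{for all }t\in E_j,\ r>0\,.
\end{equation}

Suppose that $t_j\in E_j$ in Step 3, and fix $R\ge1$. Let $J$ be the union
of the $J_i$ that meet $[t_j-Rs_j,t_j+Rs_j]$. Since $|J_i|\le d$ on $J_i$
and $d(t_j)\le s_j$, we have $|J|\le CRs_j$. By \eqref{e:max},
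$m_j(J)\le(2+o(1))|J|$. In the limit, we get a bounded open interval
$I\supset(-R,R)$ with $\pi_\#\mu(I)\le2|I|$. As $R$ is arbitrary, equality
holds in \eqref{e:proj}. So \eqref{e:rigid} applies to every such limit.

\smallskip
\emph{Step 5: The contradiction.}
Apply this with $s_j=h(t_j)$. It follows that, uniformly for $t\in E_j$,
there are affine functions $\ell$ with
\[
\fint_{D_{h(t)}(z(t))}\big|\,w-\ell+|x_2-b(t)|\,\big|=o(h(t))
\]
and, by the smooth convergence in Lemma \ref{l:cpt},
\[
\nabla w(X^+(t,h(t)))=\nabla\ell-e_2+o(1)\,.
\]
By the definition of $h(t)>0$, there is $s\in[h(t)/2,h(t))$ for which
$(t,s)$ is not a wedge pair. The integral bound in \eqref{e:pair} holds
for this $s$ and $\ell$, so we must have $|\nabla\ell|>M$. Thus
$|\nabla w(X^+(t,h(t)))|\ge M-2$. Integrating the Hessian bound in
\eqref{e:hyp} along paths in $\cR$ gives, for $t\in E_j$ and
$(t',s)\in\cR$,
\begin{equation}\label{e:big}
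|\nabla w(X^+(t',s))|\ge M-C\quad\text{if }|t'-t|\le\frac{h(t)}2
\text{ and }\frac{h(t)}2\le s\le2h(t)\,.
\end{equation}

By the Vitali covering lemma, there are finitely many points $t^i\in E_j$
so that, with $h_i=h(t^i)$, the intervals $(t^i-h_i,t^i+h_i)$ are disjoint
and $\sum_ih_i\ge1/10$. The function
\[
\tilde d(t)=\max\Big\{d(t),\ \max_i\,(h_i-|t-t^i|)\Big\}
\]
is $1$-Lipschitz, is at least $d$, and lies between $h_i/2$ and $3h_i/2$
when $|t-t^i|\le h_i/2$. Lemma \ref{l:sq}, applied with $\tilde d$, and
\eqref{e:big} give
\[
\frac{(M-C)^2}{10}\le\int_{-2}^2|\nabla w(X^+(t,\tilde d(t)))|^2\,dt
\le C_0\,M\,.
\]
This is false for $M$ large.
\end{proof}

\section{The smallest bad scale}

We now return to surfaces and combine Proposition \ref{p:key} with Section
\ref{s:env}.

\begin{proof}
(of Theorem \ref{t:cyl}).
If not, there are $\epsilon_j\to0$ and surfaces $\Sigma_j$, each having an
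$\epsilon_j$-flat cylinder that is not good. Call such a cylinder bad.

Fix $j$. Since $\Sigma_j$ is smooth and properly embedded, inside any
sufficiently small cylinder contained in a given one it is $C^1$ close to
a single plane through the center. If the small cylinder is
$\epsilon_j$-flat, then this plane has small slope, and so the cylinder is
good. Hence, after passing to smaller cylinders finitely many times, we
find a bad cylinder that contains no bad cylinder of at most half its
radius.

Move this cylinder to $\cC(0,e_3,1)$ by a similarity. With the orientation
chosen as in Section \ref{s:env}, the integrand becomes $F(\pm R_j\nu)$
for a rotation $R_j$. A subsequence of these integrands converges
smoothly. Let $\hat a_j$ be the corresponding maps in \eqref{e:graph}, and
let $L$ be the positive square root of $\lim D\hat a_j(0)$. Let $u_j$ and
$\hat K_j$ be the envelope and the singular set from Section \ref{s:env}.
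On $U=L^{-1}(D_{1/3})$, set
\[
w_j(x)=\frac{u_j(Lx)}{\epsilon_j}\,,\qquad K_j=L^{-1}(\hat K_j)\,,\qquad
a_j(q)=\frac{L^{-1}\big(\hat a_j(\epsilon_jL^{-1}q)-\hat a_j(0)\big)}
{\epsilon_j}\,.
\]
We have $|\nabla w_j|\le C\epsilon_j^{-1/2}$. On the disk of radius
$2C\epsilon_j^{-1/2}$, $Da_j-I$ and its derivatives tend to zero
uniformly. Cutting off $a_j(q)-q$ between these two radii makes this true
on all of $\RR^2$.

Let $\Lambda_j$ be a small multiple of $\epsilon_j^{-1/2}$. Then Lemma
\ref{l:env} gives (A1)--(A3), and Lemma \ref{l:ind} gives (A4). Since
$w_j\ge-1$ and $w_j(0)\le0$, the weak Harnack inequality bounds $w_j$ in
$L^1_{\rm loc}(U)$. By Proposition \ref{p:key},
$\hat K_j\cap\overline{D_{1/4}}=\emptyset$ for $j$ large. The graph of
$u_j$ over $D_{1/4}$ then shows that the cylinder is good, a
contradiction.
\end{proof}

We can assume that $\epsilon_0\le1/10$. Theorem \ref{t:main} follows by
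removing the sheets one at a time, starting from the bottom.

\begin{proof}
(of Theorem \ref{t:main}).
Rescale so that $r=1$, and set $R_i=2-i/k$. Let $y\in B_\epsilon$ be a
point of the given component, and put $\Sigma_0=\Sigma$. Suppose
inductively that $i<k$ and that $\Sigma_i\ni y$ is a union of components
of $B_{R_i}\cap\Sigma$ which is oriented as a boundary.

Let $g(x)$ be the infimum of the heights of the points of $\Sigma_i$ over
$x$, and put $\rho(x)=R_i-|x|$. If $g(x)\le\epsilon_0\rho(x)/2$, then the
vertical cylinder with center $(x,g(x))$ and radius $\rho(x)/2$ is
contained in $B_{R_i}$ and is $\epsilon_0$-flat. By Theorem \ref{t:cyl},
$g$ is a positive solution with gradient at most $1$ on
$D_{\rho(x)/8}(x)$. The Harnack inequality and interior estimates give
\begin{equation}\label{e:harn}
g+\rho(x)\,|\nabla g|+\rho(x)^2\,|\nabla^2g|\le C\,g(x)
\quad\text{on }D_{\rho(x)/16}(x)\,.
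\end{equation}
We have $g(\Pi y)\le\epsilon$. Any point of $D_{R_{i+1}}$ can be reached
from $\Pi y$ by a chain of at most $C\log(2k)$ disks as in \eqref{e:harn},
with $\rho\ge1/k$ at each center. If $p=p(F)$ is large, then the smallness
condition on $g$ persists along the chain, and
\[
g+|\nabla g|+|\nabla^2g|\le(2k)^C\,\epsilon\le1/2
\quad\text{on }D_{R_{i+1}}\,.
\]

In particular, $|x|^2+g^2$ is convex. So the graph of $g$ meets
$B_{R_{i+1}}$ in a component of $B_{R_{i+1}}\cap\Sigma$, and it meets
$B_1$ in a sheet. If it contains $y$, then we are done. Otherwise, let
$\Sigma_{i+1}$ be $B_{R_{i+1}}\cap\Sigma_i$ with this graph removed. No
part of $\Sigma_i$ lies beneath the graph, so $\Sigma_{i+1}$ is again
oriented as a boundary. If this continues for $k$ steps, then the given
component lies above $k$ distinct sheets.
\end{proof}

\begin{proof}
(of Corollary \ref{c:mult}).
Each sheet has area at least $r^2$. For $k>N$, either hypothesis therefore
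excludes the second alternative in Theorem \ref{t:main}.
\end{proof}

\begin{proof}
(of Corollary \ref{c:ball}).
Let $y-re$ be the center of the touching ball, and set $s=\epsilon_0r$. A
point $z\in\cC(y,e,s)$ outside this ball satisfies
$2r\langle z-y,e\rangle\ge-|z-y|^2\ge-2s^2$. Hence the cylinder is
$\epsilon_0$-flat, and so it is good. The part of its axis beneath $y$
lies in the touching ball, so the resulting graph passes through $y$.
Interior estimates give the curvature bound.
\end{proof}

\end{document}
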